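\documentclass[12pt,leqno]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\od}{\overset{\text{\rm def}}{=}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathfrak{X}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\sh}{\mathsf{t}}

\begin{document}

\title{Phase Functions of Symplectic Transformations:
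Membrane Representation in the Uniform Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Karasev represented the phase function of a symplectic
transformation by the area of a membrane, for transformations
$C^1$-close to the identity on a simply connected manifold with
an exact symplectic form. We prove the membrane formula and the
product formula for all Hamiltonian transformations $C^0$-close
to the identity on any closed symplectic manifold. The main step
is an inequality between Floer and Novikov ranks, which requires
closeness to the identity only near one Lagrangian submanifold.
For noncompact manifolds the statement is false in every
dimension $2n\ge4$, even in the $C^\infty$-topology and with a
fixed compact support. The same examples disprove a conjecture of
Atallah, Chass\'e, Leclercq, and Shelukhin on the displacement of
Lagrangian submanifolds.
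\end{abstract}

\section{Introduction}

The {\it phase function\/} of a symplectic transformation is its
generating function in the mid-point picture. Karasev \cite{K2}
defined it on a general symplectic manifold by means of the Ether
Hamiltonian of~\cite{K1}, and expressed both this function and
its composition law through areas of membranes. His construction
has three restrictions. A certain fixed point must be unique,
which is ensured by $C^1$-closeness to the identity. The manifold
is simply connected, so that a closed $1$-form has a primitive.
The symplectic form is exact, so that areas are well defined.

We ask how much of this is needed: does every Hamiltonian
transformation that moves points only a little have a
single-valued phase function? The obstruction is a cohomology
class, whose periods are areas of thin cylinders. They are also
areas of closed surfaces, but such areas may be dense in~$\bR$,
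and so a small period is not obviously zero.

On a closed manifold the answer is positive (Theorem~\ref{main}).
The vanishing of the periods in this case has been announced by
Atallah and Shelukhin; see the end of Sec.~3. We prove a stronger
statement, in which the transformation is arbitrary outside a
neighborhood of a Lagrangian submanifold (Theorem~\ref{local}).

In the last section we show that for general symplectic manifolds
the answer is negative (Theorem~\ref{counter}). As a consequence,
a conjecture of~\cite{ACLS} is true for closed manifolds and
false in the generality in which it was stated.

\section{Membranes and periods}

Let $(\cX,\omega)$ be a connected symplectic manifold with an
Ether Hamiltonian $\cH$ and reflections $s_x$. We use only the
following facts from \cite[Sec.~7]{K2}. On a fiberwise convex
neighborhood $\cE\subset T^*\cX$ of the zero section there are
mappings $\ell,r:\cE\to\cX$ such that
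\begin{gather}
\cH_x(\ell(x,p))=p,\qquad r(x,p)=\ell(x,-p)=s_x(\ell(x,p)),
\label{chart}\\
\ell(x,0)=x,\qquad \ell^*\omega-r^*\omega=dp\wedge dx,
\nonumber
\end{gather}
and $\ell\times r$ is a diffeomorphism onto a neighborhood of the
diagonal.

Let $\gamma$ be a symplectic transformation whose graph lies in
this neighborhood. Put
$$
m^\gamma(z)\od(\ell\times r)^{-1}(\gamma(z),z),\qquad
\theta^\gamma\od(m^\gamma)^*(p\,dx).
$$
Then $m^\gamma:\cX\to T^*\cX$ is a Lagrangian embedding, and so
$\theta^\gamma$ is closed. Its projection to the base is the
{\it mid-transformation\/}~$\tilde\gamma$. Every point
$\tilde x\in\tilde\gamma^{-1}(x)$ is fixed by $s_x\circ\gamma$,
and
\begin{equation}
m^\gamma(\tilde x)=\big(x,-\cH_x(\tilde x)\big).
\label{mx}
\end{equation}
We do not assume that $\tilde\gamma$ is invertible.

The curve $t\mapsto\ell(t\,m^\gamma(z))$, $-1\le t\le1$, where
$t$ multiplies the momentum, is the {\it chord\/} from $z$ to
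$\gamma(z)$. The chords issuing from a curve $c$ sweep out the
{\it membrane}
$$
\Sigma^\gamma(c):\ (t,s)\mapsto\ell\big(t\,m^\gamma(c(s))\big),
$$
which we orient by $dt\wedge ds$.

\begin{lemma}\label{area}
For every curve $c$,
\begin{equation}
\int_{\Sigma^\gamma(c)}\omega=\int_c\theta^\gamma.
\label{areaeq}
\end{equation}
\end{lemma}

\begin{proof}
Let $v(t,s)=t\,m^\gamma(c(s))$, $0\le t\le1$. One half of the
membrane is $\ell\circ v$, and the other is $r\circ v$ with the
opposite orientation. By \eqref{chart} the area equals
$\int v^*(dp\wedge dx)$. Now apply the Stokes theorem: the form
$p\,dx$ vanishes on the zero section and on the fibers.
\end{proof}

In \cite{K2} the sides of the membrane are Ether geodesics. These
are the $\ell$-images of other centrally symmetric paths in the
same fibers of~$\cE$, so the same proof gives the same area. If
$\tilde\gamma$ is a diffeomorphism, then by \eqref{mx} a function
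$\Phi$ solves Karasev's equation $d\Phi(x)+\cH_x(\tilde x)=0$ if
and only if $d(\Phi\circ\tilde\gamma)=\theta^\gamma$. Thus the
obstruction to the existence of a phase function is the
class~$[\theta^\gamma]$.

This class can be described without $\cH$. Fix a Riemannian
metric and put
$$
\|\gamma\|_V\od\sup_{z\in V}\dist(z,\gamma(z)),\qquad
\|\gamma\|\od\|\gamma\|_{\cX}.
$$
Call a homotopy $h(t,s)$ from a loop $c$ to $\gamma\circ c$
{\it thin\/} if $\dist(h(t,s),c(s))$ is always less than the
injectivity radius at $c(s)$. Any two thin homotopies are
homotopic relative to the boundary, by linear interpolation in
normal coordinates. Hence they have the same area. Suppose that
$\|\gamma\|_V$ is less than the injectivity radius on an open
set~$V$. Integration of $\omega$ along the short geodesics from
$z$ to $\gamma(z)$ gives a $1$-form on $V$ with differential
$\gamma^*\omega-\omega=0$. So the areas of thin homotopies are
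the periods of a class
$$
\Per\gamma\in H^1(V;\bR).
$$
For sufficiently small displacements we have
\begin{gather}
\Per(\gamma''\circ\gamma')=\Per\gamma''+\Per\gamma',\qquad
\Per(f^{-1}\circ\gamma\circ f)=f^*\Per\gamma,
\label{rules}\\
\Per(\gamma'\times\gamma'')=(\Per\gamma',\Per\gamma''),\qquad
\Per\gamma=[\theta^\gamma].
\nonumber
\end{gather}
Here $f$ is a fixed symplectic transformation. The first three
rules follow by concatenating, transporting, and multiplying
short homotopies. The last one is Lemma~\ref{area}.

The {\it flux\/} of a symplectic isotopy is the class whose
periods are the areas swept out by loops. If the trajectories are
short, it equals $\Per$ of the end-point.

\section{Phase functions}

\begin{theorem}\label{main}
Let $\cX$ be a closed connected symplectic manifold with an
arbitrary Ether Hamiltonian. There is $\ve>0$ such that the
following holds for every symplectic transformation $\gamma$ with
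$\|\gamma\|<\ve$.

{\rm(i)} If $\gamma$ is Hamiltonian, then $\theta^\gamma$ is
exact. Thus the area of $\Sigma^\gamma(c)$ depends only on the
ends of~$c$.

{\rm(ii)} If $\theta^\gamma$ is exact, there are a Lipschitz
function $\Phi^\gamma$ on $\cX$ and a choice of a fixed point
$\tilde x$ of $s_x\circ\gamma$ for each $x\in\cX$ such that
\begin{equation}
d\Phi^\gamma(x)+\cH_x(\tilde x)=0
\label{phase}
\end{equation}
on an open set of full measure, and
\begin{equation}
\Phi^\gamma(x)-\Phi^\gamma(y)=\int_{\Sigma^\gamma(c)}\omega
\label{membrane}
\end{equation}
for all $x,y\in\cX$ and all curves $c$ from $\tilde y$
to~$\tilde x$.

{\rm(iii)} Let $\gamma$ be the end of a symplectic isotopy from
the identity with flux~$a$, where $|a|<\ve$ in a fixed norm on
$H^1(\cX;\bR)$. Then $[\theta^\gamma]=a$. For such $\gamma$, the
form $\theta^\gamma$ is exact if and only if $\gamma$ is
Hamiltonian.
\end{theorem}

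Nothing is assumed about the derivatives of $\gamma$, or about
the size of the isotopy that leads to it.

We need the {\it graph selector theorem\/}
\cite[Theorem~1.2]{AOS}. Let $Q$ be a closed connected oriented
manifold, $L\subset T^*Q$ a closed exact Lagrangian submanifold,
and $S$ a primitive of $p\,dx$ on~$L$. Then there is a Lipschitz
function $\Phi$ on $Q$, differentiable on a dense open set of
full measure, such that on this set $(x,d\Phi(x))\in L$ and
$\Phi(x)=S(x,d\Phi(x))$.

\begin{proof}[Proof of Theorem~\ref{main}]
Assertion (i) is a particular case of Theorem~\ref{local} and is
derived from it in Sec.~5.

To prove (ii), write $\theta^\gamma=dS^\gamma$ and let
$\Phi^\gamma$ be a selector of $m^\gamma(\cX)$. For $x$ in the
open set of the selector theorem, define $\tilde x$ by
$m^\gamma(\tilde x)=(x,d\Phi^\gamma(x))$. Then \eqref{mx} gives
\eqref{phase}, and
$$
\tilde\gamma(\tilde x)=x,\qquad \Phi^\gamma(x)=S^\gamma(\tilde x).
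$$
By density and compactness, a point $\tilde x$ with these two
properties exists for every~$x$. Formula \eqref{membrane} now
follows from \eqref{areaeq}.

To prove (iii), represent $a$ by a closed form depending linearly
on~$a$, and let $\psi$ be the time-one map of the corresponding
symplectic field. Then $\|\psi\|=O(|a|)$ and $\Per\psi=a$. The
transformation $\psi^{-1}\circ\gamma$ is the end of an isotopy
with zero flux, and so it is Hamiltonian
\cite[Theorem~10.2.5]{MS}. After decreasing $\ve$, we can apply
(i) to it. By \eqref{rules}, $\Per\gamma=a$. If $\theta^\gamma$
is exact, then $a=0$ and $\gamma$ is Hamiltonian. The converse
is~(i).
\end{proof}

\begin{corollary}\label{nodisp}
Let $Q$ be a closed Lagrangian submanifold of a closed symplectic
manifold. Then $\gamma(Q)\cap Q\ne\emptyset$ for all Hamiltonian
$\gamma$ with $\|\gamma\|$ small enough.
\end{corollary}

\begin{proof}
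Identify a neighborhood of $Q$ with a domain in $T^*Q$. By the
Stokes theorem, the periods of $p\,dx$ on $\gamma(Q)$ are areas
of thin homotopies, and these vanish by Theorem~\ref{main},\,(i).
A closed exact Lagrangian submanifold of $T^*Q$ meets the zero
section~\cite{G}.
\end{proof}

\begin{remark}
In Theorem~\ref{main},\,(ii) one cannot replace ``Lipschitz''
by~$C^1$. In suitable Darboux coordinates at a point $x$ we have
$s_x=-I$. Cutting off a rotation, we obtain a Hamiltonian
$\gamma$ that is supported in an arbitrarily small ball and
equals $s_x$ near~$x$. Then $\tilde\gamma$ is constant near~$x$.
For a $C^1$-solution $\Phi$ of \eqref{phase}, the graph of
$d\Phi$ would lie in $m^\gamma(\cX)$, and would fill it by
invariance of domain. This would make $\tilde\gamma$ injective.
\end{remark}

Let us compare Theorem~\ref{main} with earlier work. Formulas
\eqref{phase} and \eqref{membrane} extend Theorems~3.1,\,(ii) and
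3.2,\,(i) of~\cite{K2}; for symmetric spaces see also~\cite{RO}.
For $C^1$-small $\gamma$, assertion (i) is equivalent to the
discreteness of the flux group, proved by Ono~\cite{O}. For
$C^0$-small $\gamma$, the statement (i) is announced in
\cite[Sec.~1.1]{ACLS} as ongoing work of Atallah and Shelukhin.
We have not seen their proof and claim no priority for that
statement. The announcement does not include
Theorems~\ref{local} and~\ref{counter}.
Corollary~\ref{nodisp} is proved in \cite{ACLS} when
$\omega(\pi_2)$ is discrete or the image of $\pi_1(Q)$ is
torsion.

We do not know whether the last sentence of (iii) holds without
the bound on the flux. This would imply the $C^0$ flux conjecture
\cite{LMP,B}, which we do not prove.

\section{Geometric phase product}

At a caustic the function $\Phi^\gamma$ retains only one of
several branches. So we write the product in terms of the
primitive $S^\gamma$ of $\theta^\gamma$, which carries all of
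them.

Let $\cX$ be closed, let $\|\gamma'\|$ and $\|\gamma''\|$ be
small, and let $\gamma=\gamma''\circ\gamma'$. The chords joining
$z$, $\gamma'(z)$, $\gamma(z)$, $z$, in this order, form a small
loop. Denote by $\Delta(z)$ the geodesic cone over this loop with
vertex~$z$.

\begin{theorem}
If $\gamma'$ and $\gamma''$ are Hamiltonian and $\|\gamma'\|$,
$\|\gamma''\|$ are small enough, then, up to an additive
constant,
\begin{equation}
S^{\gamma}(z)=S^{\gamma''}(\gamma'(z))+S^{\gamma'}(z)
+\int_{\Delta(z)}\omega.
\label{product}
\end{equation}
\end{theorem}

\begin{proof}
The three primitives exist by Theorem~\ref{main},\,(i). Let $c$
be a curve from $w$ to~$z$. The triangles $\Delta(c(s))$ fill a
prism whose oriented boundary is
$$
\Sigma^{\gamma'}(c)+\Sigma^{\gamma''}(\gamma'\circ c)
-\Sigma^\gamma(c)+\Delta(z)-\Delta(w).
$$
Apply the Stokes theorem and \eqref{areaeq}.
\end{proof}

When the three mid-transformations are invertible,
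\eqref{product} is formula (6.3) of~\cite{K2}.

\section{Localization near a Lagrangian\\ submanifold}

Let $(Y,\omega)$ be a closed symplectic manifold and $Q\subset Y$
a closed connected oriented Lagrangian submanifold with a
relative spin structure. Let $\bK$ be the Novikov field of series
$\sum c_jT^{E_j}$, where $c_j,E_j\in\bR$ and $E_j\to+\infty$. We
write $O(T^E)$ for any expression in which all exponents are at
least~$E$.

We use the following results of Fukaya, Oh, Ohta, and Ono; for
(F1)--(F3) see \cite[Theorems A, F, G and Secs.~3.7, 4.6,
5.3]{FOOO}. Their grading variable is set equal to~$1$. Almost
complex structures on $Y$ are compatible with~$\omega$.

\smallskip
(F1) An almost complex structure $J$ determines a filtered
$A_\infty$ algebra of~$Q$. A {\it bounding cochain\/} is a
solution $b$ of its Maurer--Cartan equation with $b=O(T^E)$ for
some $E>0$. It defines the number
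$$
h(Q,b)\od\dim_\bK HF\big((Q,b),(Q,b)\big).
$$
A path $J_\tau$ gives a homotopy equivalence $\ff$ of the
algebras at its ends, which carries $b$ to
$\sum_{j\ge0}\ff_j(b,\dots,b)$. The exponents in $\ff_j$ are
nonnegative. Those in $\ff_0$ are nonempty sums of areas of
nonconstant stable $J_\tau$-holomorphic discs with boundary
on~$Q$.

\smallskip
(F2) Let $L,N$ be a transversal relatively spin pair with
bounding cochains for~$J$, and let $J_t$ be a family with
$J_0=J_1=J$. There is a differential $D=\mathfrak n+D'$ on the
$\bK$-space with basis $L\cap N$. Here $\mathfrak n$ is the
virtual count of stable $J_t$-holomorphic strips of index one,
weighted by $T^{\rm area}$. It is the ordinary signed count in
each class whose moduli space consists of regular unbroken strips
without bubbles. Every term of $D'$ contains a bounding cochain,
and $D'=O(T^E)$ if both cochains are $O(T^E)$.

\smallskip
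(F3) Let $L=\Xi_1(Q)$ and $N=\Xi_0(Q)$ be transversal, with
$\Xi_0,\Xi_1$ Hamiltonian. Transport the relative spin structure
along the isotopies. Transport $b$ by $\Xi_i$, and then along any
path from $\Xi_{i*}J$ to~$J$. Then the cohomology of $D$ has
dimension $h(Q,b)$.

\smallskip
(F4) The diagonal in $\cX\times\cX^{(-)}$, for any closed $\cX$,
has a bounding cochain with $h=\dim H^*(\cX;\bR)$
\cite[Theorem~1.9]{FOOO2}. Here $\cX^{(-)}=(\cX,-\omega)$.

\smallskip
We also use Amorim's K\"unneth theorem \cite{Am}: the product
$Q\times Q\subset Y\times Y$ has a bounding cochain with
$h=h(Q,b)^2$. For a diagonal this already follows from (F4),
since its square is again a diagonal.

For $a\in H^1(Q;\bR)$, let $\bK_a$ be the local system of rank
one with holonomy $T^{\langle a,c\rangle}$ along a loop~$c$. The
{\it Novikov rank\/} of $a$ is
$$
\beta(Q,a)\od\dim_\bK H^*(Q;\bK_a).
$$
It is computed from the cellular complex over the ring
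$\bR[H_1(Q;\bZ)/\ker a]$, which embeds in~$\bK$. So it depends
only on $\ker a$. The specialization $T=1$ cannot increase the
ranks of the differentials, and hence
$\dim H^j(Q;\bK_a)\le\dim H^j(Q;\bR)$ for all~$j$. If $a\ne0$,
then $H^0(Q;\bK_a)=0$. Therefore
\begin{equation}
\beta(Q,a)<\dim H^*(Q;\bR)\qquad\text{for}\quad a\ne0.
\label{strict}
\end{equation}

\begin{theorem}\label{local}
Let $b$ be a bounding cochain of $Q$, and let $V$ be any
neighborhood of~$Q$. There is $\ve>0$ such that for every
Hamiltonian transformation $\Xi$ of $Y$ with $\|\Xi\|_V<\ve$, the
class $a=\Per\Xi|_Q$ satisfies
\begin{equation}
h(Q,b)\le\beta(Q,a).
\label{ineq}
\end{equation}
In particular, $a=0$ if $h(Q,b)=\dim H^*(Q;\bR)$.
\end{theorem}

To obtain Theorem~\ref{main},\,(i), take
$Y=\cX\times\cX^{(-)}$, let $Q$ be the diagonal, and put
$\Xi=\gamma\times\id$. Then $a=[\theta^\gamma]$ by \eqref{rules},
and $a=0$ by~(F4).

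The last sentence of Theorem~\ref{local} follows from
\eqref{strict}. The proof of \eqref{ineq} occupies the rest of
this section and the next one. Comparison of Floer and Novikov
ranks is the method of \cite{LMP,O} in the $C^1$ case.

Identify a neighborhood of $Q$ with a domain in $T^*Q$, so that
$\omega=d\lambda$, $\lambda=p\,dx$. Let $\pi:T^*Q\to Q$ be the
projection and $W_s=\{|p|\le s\}$, where the norm is scaled so
that $W_6$ lies in this domain and in the interior of~$V$. By the
Brouwer theorem, $\Xi(V)$ contains any given compact subset of
the interior of $V$ once $\ve$ is small. On that subset
$\Xi^{-1}$ also moves points by less than~$\ve$. Below, $C$
denotes constants independent of $\Xi$ and~$\ve$.

\begin{lemma}\label{size}
Let $\alpha$ be a closed form in the class $a$. Then
$\Xi^*\lambda-\lambda-\pi^*\alpha$ is exact on $W_1$. Moreover,
$|a|\le C\ve$.
\end{lemma}

\begin{proof}
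The first statement is the Stokes theorem for a thin homotopy.
Since $\pi\circ\Xi|_Q$ is homotopic to the identity, the shift of
$\Xi(Q)$ by $-\alpha$ is exact. Let $\Phi$ be its selector. As
$\Xi(Q)\subset W_{C\ve}$, we have $|\alpha+d\Phi|\le C\ve$ almost
everywhere. For each fixed closed form $\eta$ of degree
$\dim Q-1$,
$$
\int_Q\alpha\wedge\eta=\int_Q(\alpha+d\Phi)\wedge\eta=O(\ve).
$$
Poincar\'e duality gives the estimate.
\end{proof}

This use of the selector appears in \cite{ACLS}, where it is
traced to Membrez and Opshtein. The next lemma uses the
transposition trick of Buhovsky, Humili\`ere, and
Seyfaddini~\cite{BHS}.

\begin{lemma}\label{swap}
It suffices to prove Theorem~{\rm\ref{local}} for transformations
equal to the identity on a prescribed open set $U$ that
meets~$Q$, with $\ve$ allowed to depend on~$U$.
\end{lemma}

\begin{proof}
Take a Darboux ball $B\subset W_1$ centered at a point $q\in Q$.
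The transposition $(x,y)\mapsto(y,x)$ of $B\times B$ is a unitary
map. Hence it is the time-one map of a quadratic Hamiltonian
whose flow preserves round balls. Cutting off, we obtain a
Hamiltonian isotopy supported in $B\times B$ whose end $f$ is the
transposition near $(q,q)$. Put
$$
\Theta=(\id\times\Xi)\circ f^{-1}\circ(\Xi^{-1}\times\id)\circ f.
$$
This is a Hamiltonian transformation of $Y\times Y$, and
$\|\Theta\|_{W_2\times W_2}\le C\ve$. On a fixed small
neighborhood $U$ of $(q,q)$, for all small $\ve$, it acts by
$$
(x,y)\mapsto(y,x)\mapsto(\Xi^{-1}y,x)\mapsto(x,\Xi^{-1}y)
\mapsto(x,y).
$$
By \eqref{rules}, its period class on $Q\times Q$ is $(-a,a)$.
The restricted theorem for $Q\times Q$ gives
$$
h(Q,b)^2\le\beta\big(Q\times Q,(-a,a)\big)
=\beta(Q,-a)\,\beta(Q,a)=\beta(Q,a)^2.\qedhere
$$
\end{proof}

\section{Holomorphic membranes of small area}

We compare the Floer differential in $Y$ with the one in $T^*Q$.
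Fix the structure $J$ for which $b$ is defined. There is no
control over $\Xi_{*}J$, so a general path from $\Xi_*J$ to $J$
might produce discs of very small area. We avoid them by choosing
the path in two stages.

\begin{lemma}\label{shells}
There are $E_0,\ve_0>0$ with the following properties.

{\rm(i)} A connected holomorphic curve that has nonempty boundary
in $W_1$, meets $\pa W_2$, and is $J$-holomorphic outside $W_1$
has area at least~$E_0$.

{\rm(ii)} If $\Xi$ is Hamiltonian and $\|\Xi\|_V<\ve_0$, then
there is a path from $\Xi_*J$ to $J$ along which $b$ is
transported to a bounding cochain $O(T^{E_0})$ of~$\Xi(Q)$.
\end{lemma}

\begin{proof}
Choose $\varrho>0$ so that the closed $2\varrho$-neighborhoods
$V_1$ of $\pa W_2$ and $V_2$ of $\pa W_4$ are disjoint and lie in
$W_5\setminus W_1$. By the monotonicity lemma \cite{G}, there is
$E_0>0$ such that a nonconstant $J$-holomorphic curve through the
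center of a ball of radius $\varrho$, with no boundary in the
ball, has area at least $E_0$ there. This gives~(i). Decrease
$E_0$ so that $b=O(T^{E_0})$.

Take $\ve_0$ so small that $\Xi(Q)\subset W_1$ and, for each
$w\in\pa W_2$, the ball of radius $\varrho$ about $\Xi^{-1}(w)$
is mapped by $\Xi$ into~$V_1$. Let $J'$ be a structure equal to
$\Xi_*J$ on $V_1$ and to $J$ on~$V_2$. Join $\Xi_*J$ to $J'$ by a
path constant on $V_1$, and then $J'$ to $J$ by a path constant
on~$V_2$. This is possible because compatible structures are
sections of a bundle with contractible fibers.

Let $u$ be a nonconstant stable disc with boundary on $\Xi(Q)$,
holomorphic for some structure on this path. By Lemma~\ref{size},
$\lambda$ is cohomologous to $\pi^*\alpha$ on $\Xi(Q)$. If $u$
lay in $W_5$, its area would be
$\int_{\pa u}\lambda=\int_{\pa u}\pi^*\alpha=0$. So $u$ leaves
$W_5$ and meets both $\pa W_2$ and $\pa W_4$.

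On the second stage of the path, apply monotonicity to $u$ at a
point of $\pa W_4$. On the first stage, apply it to
$\Xi^{-1}\circ u$ at a point $\Xi^{-1}(w)$, $w\in\pa W_2$. In
both cases the area of $u$ is at least~$E_0$. By (F1),
$\ff_0=O(T^{E_0})$, and (ii) follows.
\end{proof}

Now let $\Theta$ be a Hamiltonian transformation with
$\|\Theta\|_V<\ve$ and $\Theta|_U=\id$, as in Lemma~\ref{swap},
and let $a=\Per\Theta|_Q$. Fix an open coordinate ball
$B\subset Q$ whose closure lies in~$U$. Fix closed forms that
represent a basis of $H^1(Q;\bR)$ and vanish on~$B$. By
Lemma~\ref{size}, the class $a$ has a representative $\alpha$
with
$$
\alpha|_B=0,\qquad |\alpha|\le C\ve.
$$
Put
$$
\sh_s(x,p)=(x,p-s\alpha(x)),\qquad
L=\Theta^2(Q),\qquad L'=\sh_2(L).
$$
For small $\ve$, both $L$ and $L'$ lie in $W_{C\ve}$ and coincide
with the zero section over~$B$. The submanifold $L'$ is exact. We
give $L$ and $L'$ the relative spin structures transported
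from~$Q$. The background class on $T^*Q$ is then $\pi^*w_2(Q)$.

The square of $\Theta$ is taken in order to remove a sign
ambiguity. Two closed exact Lagrangian submanifolds of $T^*Q$
with relative spin structures are called {\it equivalent\/} if
there are integral Floer classes between them whose products are
the units; we disregard shifts of the grading. Exact Lagrangian
isotopies give equivalences. Equivalences induce isomorphisms of
Floer cohomology with coefficients in any local system on $T^*Q$,
and this cohomology can be computed with tame almost complex
structures; see \cite[Sec.~3]{AK}.

By a theorem of Abouzaid \cite[Lemma~C.1]{Ab}, together with the
vanishing of the Maslov class \cite{Kr}, every closed exact
Lagrangian submanifold of $T^*Q$ is equivalent to the zero
section $Q_\xi$ twisted by some local system of rank one
over~$\bZ$, that is, by some $\xi\in H^1(Q;\bZ/2)$.

\begin{lemma}\label{square}
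The submanifold $L'$ is equivalent to the untwisted zero section.
\end{lemma}

\begin{proof}
By Lemma~\ref{size}, $\Theta'=\sh_1\circ\Theta:W_1\to T^*Q$ is an
exact symplectic embedding. The isotopies leading to $\Theta$ and
$\sh_1$ lift it to the background bundle, so that it acts on
relative spin structures. It preserves equivalences between
submanifolds of the interior of $W_1$. Indeed, for a structure of
contact type along the boundary, holomorphic polygons do not
leave an exactly embedded Liouville domain \cite[Lemma~7.2]{AS}.
It also commutes with twisting by $H^1(Q;\bZ/2)$, since it is
homotopic to the inclusion.

Let $\Theta'(Q)\simeq Q_\xi$. Then
$$
\Theta'(\Theta'(Q))\simeq\Theta'(Q_\xi)=\Theta'(Q)_\xi
\simeq Q_{2\xi}=Q.
$$
Finally, the submanifolds
$(\sh_{2-s}\circ\Theta\circ\sh_s\circ\Theta)(Q)$, $0\le s\le1$,
have Liouville class $a-sa+a-(2-s)a=0$. They form an exact
isotopy from $L'$ to $\Theta'(\Theta'(Q))$.
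\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
As in \cite{S,BHS}, fix a Morse function $F$ on $Q$ with all its
critical points in~$B$. Let $k$ be their number, and scale $F$ so
that $|dF|\ge3$ outside~$B$. Let $N$ be the graph of
$\delta\,dF$. It is the image of $Q$ under a Hamiltonian
transformation with displacement $O(\delta)$. Fix $\delta>0$ so
small that this displacement is less than $\ve_0$, that $N$ and
$W_{2\delta}$ lie in the interior of $W_1$, and that
\begin{equation}
2k\delta\osc F<E_0,\qquad \osc F\od\max F-\min F.
\label{delta}
\end{equation}
From now on $\ve$ is small compared with~$\delta$. Then
$L\subset W_\delta$, and $L$ meets $N$ transversally, exactly at
the $k$ critical points of~$F$.

Extend $J$ from $W_5$ to $T^*Q$ so that it is of contact type at
infinity. Choose a family $J_t$ close to $J$, equal to $J$ for
$t=0,1$ and outside $W_1$, for which all strips in $T^*Q$ with
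boundary on $L$ and $N$ are regular. A generic family has this
property, since each strip has its ends inside~$W_1$. We use the
same perturbation of $J$ in~$Y$.

{\it Step {\rm1:} all strips in $T^*Q$ have small area.}
We use a form of Fukaya's trick~\cite{F}. Let
$\chi=\chi_0(|p|/\delta)$, where $\chi_0$ is a fixed function
equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$
\rho(x,p)=\big(x,\,p-2\chi(x,p)\,\alpha(x)\big).
$$
For small $\ve/\delta$ this is a diffeomorphism of $T^*Q$. It
maps $L$ to~$L'$. It fixes $N$ pointwise, because $\alpha=0$ over
$B$ and $\chi=0$ on the rest of~$N$. We have
\begin{equation}
\rho^*\omega=\omega-2\,d\chi\wedge\pi^*\alpha,\qquad
|d\chi\wedge\pi^*\alpha|=O(\ve/\delta).
\label{rho}
\end{equation}
Hence, for small $\ve/\delta$,
$$
\rho^*\omega(v,J_tv)\ge\tfrac12\,\omega(v,J_tv)
\qquad\text{for all }v.
$$
In particular, $\rho_*J_t$ is tame.

Let $u$ be a $J_t$-holomorphic strip for $(L,N)$ with ends $x,y$.
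Then $\rho\circ u$ is a strip for the exact pair $(L',N)$. A
primitive of $\lambda$ on $L'$ is constant over $B$, and a
primitive on $N$ is $\delta F$. So the area of $\rho\circ u$ is
$\delta|F(x)-F(y)|$, and
\begin{equation}
\int u^*\omega\le2\delta\osc F.
\label{small}
\end{equation}
Let $D_0$ be the $k\times k$ matrix that counts the strips of
index one in $T^*Q$ with signs and weights $T^{\rm area}$. By
\eqref{small} and compactness, its entries are finite sums of
powers $T^E$ with $0<E\le2\delta\osc F$.

{\it Step {\rm2:} the cohomology of $D_0$.}
The correspondence $u\mapsto\rho\circ u$ is a bijection onto the
$\rho_*J_t$-holomorphic strips for $(L',N)$. The differential of
$\rho$ identifies the linearized problems and the relative spin
structures, so regularity and signs are preserved. By \eqref{rho}
and the Stokes theorem,
$$
\int u^*\omega=\int(\rho\circ u)^*\omega
+2\int_{\pa_Lu}\pi^*\alpha,
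$$
where $\pa_Lu$ is the part of the boundary on~$L$. The first term
disappears from the weights if we multiply each generator $x$ by
$T^{\pm\delta F(x)}$. The second term gives the holonomy of
$\bK_{\pm2a}$ along the strip. Thus $D_0$ is the Floer
differential of the exact pair $(L',N)$ with coefficients in this
local system. Both $L'$ and $N$ are equivalent to the zero
section, the former by Lemma~\ref{square}. So the cohomology is
$H^*(Q;\bK_{\pm2a})$, and
\begin{equation}
k-2\rank D_0=\beta(Q,\pm2a)=\beta(Q,a).
\label{loc}
\end{equation}

{\it Step {\rm3:} comparison with the differential in $Y$.}
Give $L$ and $N$ the bounding cochains of
Lemma~\ref{shells},\,(ii), and let $D$ be the differential
of~(F2). By (F3),
\begin{equation}
k-2\rank D=h(Q,b).
\label{glob}
\end{equation}
By Lemma~\ref{shells},\,(i), a stable strip in $Y$ of area less
than $E_0$ lies in~$W_2$. It has no bubbles, since spheres in
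$W_2$ and discs in $W_2$ with boundary on $L$ or $N$ have zero
area. If its index is one, it is unbroken, by regularity.
Conversely, all strips in $T^*Q$ have area less than $E_0$, by
\eqref{small} and \eqref{delta}, and so they lie in $W_2$ as
well. Now (F2) gives
$$
D=D_0+O(T^{E_0}).
$$

All entries of these matrices have nonnegative exponents, so
their minors also differ by $O(T^{E_0})$. Every exponent in a
minor of $D_0$ is at most $2k\delta\osc F<E_0$. Hence a nonzero
minor of $D_0$ gives a nonzero minor of $D$, and
$\rank D\ge\rank D_0$. Together with \eqref{loc} and
\eqref{glob}, this is \eqref{ineq} for~$\Theta$.
Lemma~\ref{swap} completes the proof.
\end{proof}

\section{The noncompact case}

On a noncompact manifold the form $\theta^\gamma$ is exact if
$\cX$ is simply connected. It is also exact if $\omega=d\nu$ and
$\gamma$ is Hamiltonian, since by \eqref{areaeq} its periods are
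those of the exact form $\gamma^*\nu-\nu$. The latter case covers
all open surfaces. So one could expect Theorem~\ref{main} to hold
on every symplectic manifold, at least for transformations with a
fixed compact support. Likewise, the conclusion of
Corollary~\ref{nodisp} is conjectured in \cite[Sec.~1.2]{ACLS}
for closed Lagrangian submanifolds of arbitrary connected
symplectic manifolds without boundary. Both statements are false.

\begin{theorem}\label{counter}
{\rm(i)} For each $n\ge2$ there are a connected symplectic
manifold $\cX$ of dimension $2n$, a Lagrangian torus
$Q\subset\cX$, and transformations $\gamma_j$ generated by
Hamiltonians supported in one compact set, such that
$$
\gamma_j\to\id\ \text{ in }C^\infty,\qquad
\Per\gamma_j\ne0,\qquad \gamma_j(Q)\cap Q=\emptyset.
$$
For any Ether Hamiltonian on $\cX$ and all large $j$, the
transformation $\gamma_j$ has no single-valued phase function.

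{\rm(ii)} For each $n\ge3$ there are a closed symplectic manifold
of dimension $2n$, a Lagrangian torus $Q$ with a neighborhood
$V$, and Hamiltonian transformations $\Xi_j$ such that
$\Xi_j|_V\to\id$ in $C^\infty$ and $\Per\Xi_j|_Q\ne0$. Thus the
conclusion $a=0$ in Theorem~{\rm\ref{local}} requires a
hypothesis on~$Q$.
\end{theorem}

Both examples are obtained by carrying a small ball around a
sphere with zero Chern number. Related constructions are used by
McDuff \cite{M} for blow-ups and by Chekanov and Schlenk
\cite{CS} for Lagrangian tori.

Let $P$ be the blow-up of $\mathbb{C}P^m$, $m\ge2$, at three
points. Choose the small areas $w_1,w_2,w_3$ of lines in the
exceptional divisors so that the group
$$
G=\bZ(w_1-w_3)+\bZ(w_2-w_3)
$$
is dense in~$\bR$. The manifold $P$ is simply connected, and the
three lines have equal Chern numbers. So there are spheres
$u_1,u_2$ in $P$ with zero Chern number and areas $w_1-w_3$,
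$w_2-w_3$. Our convention is that the field $v$ of a Hamiltonian
$H$ satisfies $\omega(v,\cdot)=dH$.

\begin{lemma}\label{push}
There are Darboux balls $e,e':B\to P$ with disjoint closures such
that, for each $u\in\{u_1,u_2\}$, there is a smooth family
$g_{s,t}$, $(s,t)\in[0,1]^2$, of symplectic transformations of
$P$ with the following properties.

{\rm(i)} $g_{s,t}=\id$ for $t=0$ and for $s$ near $0$ and~$1$.

{\rm(ii)} All $g_{s,t}$ are the identity on $e'(B)$, and all
$g_{s,1}$ are the identity on~$e(B)$.

{\rm(iii)} Let $H_{s,t}$ be the Hamiltonian of the loop
$s\mapsto g_{s,t}$ that vanishes on $e'(B)$. Then $H_{s,1}$
equals a constant $\kappa(s)$ on $e(B)$, and
$$
\int_0^1\kappa(s)\,ds=\pm\int u^*\omega.
$$
\end{lemma}

\begin{proof}
Regard $u$ as a smooth map $[0,1]^2\to P$ equal to a base point
near the boundary. Its Chern number is zero, so there is a
symplectic frame along $u$ equal to a fixed frame near the
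boundary. The Darboux theorem with parameters turns the frames
into symplectic embeddings $e_{s,t}:2B\to P$ of a small ball,
with $e_{s,t}(0)=u(s,t)$ and $e_{s,t}=e$ near the boundary. The
same $e$ serves for both spheres. The spheres do not cover $P$,
so for small $B$ all these embeddings avoid the closure of
another Darboux ball~$e'(B)$.

The field $\pa_te_{s,t}$ on $e_{s,t}(2B)$ has a unique
Hamiltonian vanishing at $u(s,t)$. Multiply it by
$\zeta\circ e_{s,t}^{-1}$, where $\zeta$ has compact support in
$2B$ and equals $1$ on~$B$. Let $t\mapsto g_{s,t}$ be the
resulting flow. Then $g_{s,t}\circ e=e_{s,t}$ on $B$, and (i) and
(ii) hold.

The functions $H_{s,t}$ exist because $P$ is simply connected,
and $H_{s,1}$ is constant on $e(B)$ by~(ii). Let $c$ be an arc
from $e'(0)$ to $e(0)$. Apply the Stokes theorem to the map
$(s,t,\sigma)\mapsto g_{s,t}(c(\sigma))$ of the cube. The faces
$s=0$, $s=1$, $t=0$, and $\sigma=0$ have zero area. The face
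$\sigma=1$ is~$u$. The face $t=1$ has, up to sign, the area
$$
\int_0^1\big(H_{s,1}(e(0))-H_{s,1}(e'(0))\big)\,ds
=\int_0^1\kappa(s)\,ds.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
(i) Take $m=n$. We join the two balls by a rod. Choose $\eta>0$
with $[-2\eta,2\eta]^{2n}\subset B$, and put
$$
K=[-\eta,\eta]^{2n},\qquad
R=(-2\eta,2\eta)\times(-\eta,\eta)^{2n-1},\qquad
P^\circ=P\setminus\big(e(K)\cup e'(K)\big).
$$
Form $\cX$ from $P^\circ$ and $R$ by identifying $z\in R$ with
$e(z)$ if $z_1>\eta$, and with $e'(z)$ if $z_1<-\eta$. The
identification is symplectic, and its graph is closed in
$R\times P^\circ$. So $\cX$ is a connected Hausdorff symplectic
manifold without boundary. Functions and forms on $P$ that vanish
on $e(B)\cup e'(B)$ extend by zero to $\cX$, with compact
support. In the same way, $g_s=g_{s,1}$ is a compactly supported
loop of symplectic transformations of~$\cX$.

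Let $\varphi$ be a function on $P$ equal to $1$ on $e(B)$ and to
$0$ on $e'(B)$. The form $d\varphi$ extends to a closed compactly
supported form $\mu_0$ on~$\cX$. It has period $1$ on a suitably
oriented embedded loop $c$ that passes once through the rod. A
neighborhood of $c$ is symplectomorphic to a neighborhood of
$S^1\times\{0\}$ in $T^*S^1\times\bR^{2n-2}$. Let
$\vartheta\in\bR/\bZ$ be the coordinate on $S^1$, and let $Q$ be
the product of $S^1$ with a small Lagrangian torus in
$\bR^{2n-2}$. Choose a compactly supported function $f$ such that
$\mu=\mu_0-df$ equals $d\vartheta$ near~$Q$.

Let $\psi_\tau$ be the flow of the field $v$ with
$\omega(v,\cdot)=\mu$. Near $Q$ it shifts the momentum in
$T^*S^1$. Therefore, for small $\tau\ne0$,
\begin{equation}
\psi_\tau(Q)\cap Q=\emptyset,\qquad
\Per\psi_\tau=\tau[\mu]\ne0.
\label{psi}
\end{equation}

We claim that $\psi_\tau$ is Hamiltonian for all $\tau\in G$. Put
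$\tau(s)=\int_0^s\kappa$. The isotopy
$g_s^{-1}\circ\psi_{\tau(s)}$ is generated by the forms
$$
g_s^*\big(\kappa(s)\mu-dH_{s,1}\big)
=d\Big[\big((\kappa(s)\varphi-H_{s,1})-\kappa(s)f\big)
\circ g_s\Big].
$$
The function $\kappa(s)\varphi-H_{s,1}$ vanishes on both balls,
so the expression in square brackets is a compactly supported
function on~$\cX$. The isotopy is therefore Hamiltonian. It ends
at $\psi_{\tau(1)}$, where $\tau(1)=\pm\int u^*\omega$.

This applies to $u=u_1$ and to $u=u_2$. Products of the two
isotopies and their inverses give all $\psi_\tau$, $\tau\in G$,
by Hamiltonians supported in one compact set. It remains to take
$\gamma_j=\psi_{\tau_j}$ with $\tau_j\in G\setminus\{0\}$,
$\tau_j\to0$, and to use \eqref{psi}. For large $j$ the
mid-transformation of $\gamma_j$ is a diffeomorphism and
$[\theta^{\gamma_j}]=\Per\gamma_j\ne0$. So there is no phase
function.

(ii) Take $m=n-1$ and $Y=P\times\bT^2$ with the form
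$\omega+dI\wedge d\vartheta$, where $\vartheta,I\in\bR/\bZ$. The
mappings
$$
\widehat g_t(z,\vartheta,I)=\big(g_{\vartheta,t}(z),\ \vartheta,\
I+H_{\vartheta,t}(g_{\vartheta,t}(z))\big)
$$
form a symplectic isotopy starting at the identity. It is
stationary on $e'(B)\times\bT^2$, which carries all of $H_1(Y)$,
and so it is Hamiltonian. On $V=e(B)\times\bT^2$ the map
$\widehat g_1$ is $I\mapsto I+\kappa(\vartheta)$. Compose it with
the Hamiltonian shear
$I\mapsto I-\kappa(\vartheta)+\int_0^1\kappa$. The result acts on
$V$ as the shift of $I$ by $\pm\int u^*\omega$.

Thus every shift of $I$ by $\tau\in G$ is the restriction to $V$
of a Hamiltonian transformation of~$Y$. Let $Q$ be the product of
a Lagrangian torus in $e(B)$ with the circle $I=0$, and let
$\tau\to0$ in $G\setminus\{0\}$. The period on that circle
is~$\tau$.
\end{proof}

Our results leave open the case of noncompact manifolds with a
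nonexact form and bounded geometry.

\end{document}
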